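# On disjoint minimal graphs over manifolds with non-negative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove both parts of Meeks' connected graph conjecture on every complete manifold with $\mathrm{Ric}\ge0$. At most two disjoint open sets carry positive minimal graphs with zero boundary values, and a graph of sublinear growth excludes any other. When there are two graphs, their domains fill the manifold up to a set of density zero at infinity. Nothing is assumed about dimension, sectional curvature, volume growth or boundary regularity.

&nbsp;

This paper concerns Liouville properties of the minimal hypersurface equation on unbounded domains. We say that a non-empty open set $\Omega$ in a Riemannian manifold $M$ *supports* $u\in C^\infty(\Omega)\cap C(\overline\Omega)$ if

$$\operatorname{div}\left(\frac{Du}{\sqrt{1+|Du|^2}}\right)=0\quad\text{in }\Omega,\tag{MSE}$$

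$u>0$ in $\Omega$, and $u=0$ on $\partial\Omega$. The set $\Omega$ may be disconnected and irregular. We extend $u$ by zero to $M$.

**Theorem A.** *Let $M$ be a connected, complete manifold of dimension $m\ge2$ with $\mathrm{Ric}\ge0$, and let $B_R$ be the ball of radius $R$ about a fixed point $o$. Suppose that disjoint open sets $\Omega_1,\Omega_2$ support $u_1,u_2$. Then:*

*(i) there is $\theta>0$ such that, for $i=1,2$ and all large $R$, the set $\Omega_i\cap B_R$ contains a ball of radius $\theta R$ on which $u_i\ge\theta R$;*

*(ii) $\mathrm{vol}\big(B_R\setminus(\Omega_1\cup\Omega_2)\big)=o(\mathrm{vol}(B_R))$ as $R\to\infty$;*

*(iii) no open set disjoint from $\Omega_1\cup\Omega_2$ supports a solution.*

Applied to the positive and negative parts of an entire solution, (i) gives the Liouville theorem of Colombo, Mari and Rigoli [10] and its sharp form due to Ding [13]. In Theorem A, however, the two graphs need not be parts of one solution, and no upper bound is placed on their growth.

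## 1. Introduction

Let $r$ be the distance from $o$. Bombieri, De Giorgi and Miranda [4] showed that $\mathbb R^m$ has the following property:

- $(\mathscr B)$ entire solutions of (MSE) whose negative part is $o(r)$ are constant.

Its extension to manifolds with $\mathrm{Ric}\ge0$ took several steps. Positive solutions were treated by Colombo, Magliaro, Mari and Rigoli [9] and by Ding [11]. Property $(\mathscr B)$ was obtained under additional curvature or volume conditions in [8, 12], with $O(r/\log r)$ in place of $o(r)$ in [10], and in general in [13].

A non-constant entire solution splits, at any intermediate level, into two graphs with zero boundary values. Meeks conjectured, originally for $\mathbb R^2$ (see [21]), that rigidity survives when the pieces are not required to fit together:

- $(\mathscr M1)$ at most two pairwise disjoint open sets support solutions;
- $(\mathscr M2)$ at most one does, if the solutions are $o(r)$.

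In $\mathbb R^m$, Li and Wang [20] bounded the number of sets by $(m+1)2^{m+1}$. Tkachev [25] lowered the bound to $e(m+1)^2$, and to $3$ in the plane. Benedetti and Nelli [3] obtained $(\mathscr M1)$ in low dimensions under growth conditions. Very recently the planar conjecture was settled in [27], and [28] treats the conjecture in $\mathbb R^m$. We claim no novelty for $(\mathscr M1)$ and $(\mathscr M2)$ in Euclidean space.

Theorem A establishes both properties under the sole condition $\mathrm{Ric}\ge0$. To our knowledge, neither was known on general manifolds of non-negative sectional curvature.

The obstacles are those described in [10]. A Ricci bound does not control the Laplacian of $r$ on a graph, and $M$ may collapse at infinity. So there is no monotonicity formula and no Euclidean isoperimetric inequality on the graph. Nor can one pass to a blow-down and use the strong maximum principles of Simon [23] and Ilmanen [17].

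We work on $M\times(0,\infty)$ with the sum $f$ of the distances to the two subgraphs, measured in a metric of hyperbolic type and normalised to have infimum zero. The proof has three steps.

1. The function $f$ satisfies a Caccioppoli inequality. As in [10], an exponential gain beats polynomial volume growth at the price of a logarithm. Working one dyadic scale at a time makes this loss summable, and (i) follows.
2. Functions on a graph extend to its subgraph as Lipschitz functions, up to an error governed by their total variation. This gives a local Sobolev inequality which is insensitive to collapse.
3. With these tools, smallness of $f$ propagates from one point to most of the region above the graphs. This gives (ii) and (iii).

Several ingredients have classical sources. Adding the distances to two minimal hypersurfaces goes back to the work of Frankel [14] and Kasue [19]; see also [7]. Statement (i) is a nonlinear counterpart of the growth estimate of Alt, Caffarelli and Friedman [2]. Step 2 combines a boundary identity of Reilly type [22] with the test functions of [4, 26]. Sobolev and Poincaré inequalities on minimal graphs were proved by Bombieri and Giusti [5] in Euclidean space, and by Ding [12] in the non-collapsed case.

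## 2. Preliminary lemmas

Let $\sigma$ be the metric of $M$, let $n=m+1$, and let $N=M\times(0,\infty)$, with points $X=(x,t)$. Gradients $\nabla$, norms, integrals and balls $\mathcal B_r(X)$ refer to $\sigma+dt^2$. The measure of a set, in its natural dimension, is written $|\cdot|$. From now on $r$ denotes a radius. Constants $C,c>0$ depend only on $m$, unless a subscript indicates otherwise. We also use the complete metric

$$\hat\sigma=t^{-2}(\sigma+dt^2).$$

Multiplying lengths in $M$, the coordinate $t$ and the solutions by one constant preserves (MSE), the condition $\mathrm{Ric}\ge0$ and $\hat\sigma$. We call $\mathcal B_r(X)$ *admissible* if $t(X)\ge10r$. To *normalise* it means to rescale so that $r=1$, and then to divide all measures by $|\mathcal B_1|$.

We use the Bishop–Gromov inequality freely. We also use Buser's inequality [6],

$$\int_{\mathcal B_r}|F-\bar F|\le Cr\int_{\mathcal B_r}|\nabla F|,\tag{1}$$

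where $\bar F$ is the mean of $F$. Together they imply (see [15]) that, for a normalised ball,

$$\|F\|_{L^{n/(n-1)}}\le C\int|\nabla F|\qquad\text{if }\operatorname{supp}F\Subset\mathcal B_5.\tag{2}$$

Both (1) and (2) hold for $F\in BV$.

The De Giorgi–Stampacchia iteration will be needed in the following form. Let $\alpha\in(0,1)$ and $\beta>0$, and let $\mathcal V$ be positive and non-decreasing on $[a,b]$. Then

$$\mathcal V(k)^{1-\alpha}\le A\Big(\frac{b-a}{k'-k}\Big)^{\beta}\mathcal V(k')\ \text{ for all }k<k'\quad\Longrightarrow\quad\mathcal V(b)\ge2^{-\beta/\alpha^2}A^{-1/\alpha}.\tag{3}$$

To see this, iterate along $k_j=a+2^{-j}(b-a)$.

In the rest of this section $\Omega$ supports $u$. The subgraph $E=\{(x,t)\in N:t\le u(x)\}$ is closed in $N$. Its boundary $\Sigma$, the graph over $\Omega$, is a smooth, properly embedded minimal hypersurface of $N$. Put $\rho=\operatorname{dist}_{\hat\sigma}(\cdot,E)$, and define almost everywhere the unit vector field

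$$\nu=\frac{\partial_t-Du}{\sqrt{1+|Du|^2}}\ \text{ on }E,\qquad\nu=t\nabla\rho\ \text{ on }N\setminus E.$$

On $E$, the field $\nu$ is divergence free and $\langle\nu,\partial_t\rangle>0$. On $\Sigma$, it is the outer normal. Hence, for Lipschitz $F\ge0$ with compact support in $N$,

$$\int_\Sigma F=\int_E\langle\nu,\nabla F\rangle\le\int_E|\nabla F|.\tag{4}$$

For a normalised admissible ball, (2) and (4) give

$$|\Sigma\cap\mathcal B_4|\le C,\qquad\|F\|_{L^{n/(n-1)}(E)}\le C\int_E|\nabla F|\quad\text{if }\operatorname{supp}F\Subset\mathcal B_5.\tag{5}$$

**Lemma 1.** *For each $L>0$ there is $A=A(m,L)\ge1$ with the following property. If $\rho(y,t)\le L$, then $B_{At}(y)$ contains a ball of radius $t/A$ on which $u\ge t/A$.*

*Proof.* Let $Y\in E$ be a $\hat\sigma$-nearest point to $(y,t)$. Since $\log t$ is $1$-Lipschitz for $\hat\sigma$, we have $e^{-L}t\le t(Y)\le e^Lt$, and the projection of $Y$ is within distance $Le^Lt$ of $y$.

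Normalise the ball of radius $t(Y)/10$ about $Y$, and let $\mathcal V(k)=|E\cap\mathcal B_k|$. Applying (5) to $(k'-\operatorname{dist}(\cdot,Y))_+$ gives $(k'-k)\mathcal V(k)^{1-1/n}\le C\mathcal V(k')$. Thus $\mathcal V(1)\ge c$ by (3).

By the Heintze–Karcher inequality [16], the points of $\mathcal B_1$ within distance $b\le1$ of $\Sigma$ have volume at most $2b|\Sigma\cap\mathcal B_2|\le Cb$. So $E\cap\mathcal B_2$ contains a ball of radius $c$, whose projection gives the required ball. ∎

The next lemma is the reason for introducing $\hat\sigma$.

**Lemma 2.** *For every $0\le\varphi\in\mathrm{Lip}_c(N)$ we have $\int_N\langle\nu,\nabla\varphi\rangle\ge0$.*

*Proof.* For $P\in\Sigma$, let $\gamma(P,s)$ be the unit speed $\hat\sigma$-geodesic leaving $E$ orthogonally at $P$, and let $s_P\in(0,\infty]$ be its cut time. Then $\gamma$ maps $\{0<s<s_P\}$ diffeomorphically onto a set of full measure in $N\setminus E$, and $\partial_s\gamma=t\nu$.

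In the product metric, the hypersurfaces $\gamma(\cdot,s)$ therefore move with normal speed $t$. Let $H$ be their mean curvature and $\Delta_s$ their Laplacian. Since $\partial_t$ is parallel, $\Delta_st=-H\langle\nu,\partial_t\rangle$. Hence

$$\partial_sH=-\Delta_st-\big(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)\big)t\le\langle\nu,\partial_t\rangle H.$$

As $H=0$ at $s=0$, we get $H\le0$. The area element $\mathcal J$ satisfies $\mathcal J(P,0)=1$ and $\partial_s\mathcal J=tH\mathcal J\le0$. Integrating by parts in $s$,

$$\int_{N\setminus E}\langle\nu,\nabla\varphi\rangle=\int_\Sigma\int_0^{s_P}\partial_s(\varphi\circ\gamma)\,\mathcal J\,ds\ge-\int_\Sigma\varphi.$$

Now add the identity in (4). ∎

The extension lemma below uses the Jenkins–Serrin theorem [18] in its Riemannian form [1, 24]. On a compact manifold with smooth boundary of non-negative mean curvature, (MSE) has a solution, smooth up to the boundary, for any smooth Dirichlet data.

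**Lemma 3.** *Let $\mathcal B_1$ be a normalised admissible ball, and let $T\Subset\Sigma\cap\mathcal B_4$ be open in $\Sigma$ with smooth boundary. Let $\lambda\in(0,1]$, $\tau>0$ and $k\in\mathbb N$. There is a Lipschitz function $h:E\to[0,1]$, with compact support in $\mathcal B_5$, such that*

$$\int_\Sigma|h-\mathbf 1_T|\le\tau,\qquad\int_Eh\le C\Big(\frac{|T|}{\lambda}\Big)^{1/2},\tag{6}$$

$$\int_{E\cap\mathcal B_2}\Big(|\nabla h|-\frac4\lambda\Big)_+\le C_k\Big(\lambda\,|\partial T\cap\mathcal B_3|+\lambda^k|T|\Big)+\tau.\tag{7}$$

*Proof. Step 1: an auxiliary minimal graph over $E$.* Choose a compact smooth domain $\mathcal D\subset E\cap\mathcal B_5$ that agrees with $E$ near $\overline{\mathcal B_4}$. Multiply its metric by $e^{2\chi}$, where $|\chi|\le1$ and $\chi=0$ on $\mathcal B_4\cup\partial\mathcal D$. We take the outer normal derivative of $\chi$ non-negative, and large where $\partial\mathcal D$ is not minimal. This makes $\partial\mathcal D$ mean convex and changes nothing in $\mathcal B_4$.

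Fix a smooth non-decreasing function $\Phi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, whose derivative first increases and then decreases. On $T$, let $z$ be the intrinsic distance from $\partial T$. For small $\varepsilon>0$, let $v$ solve (MSE) on $\mathcal D$ with data $\lambda\Phi(z/\varepsilon)$ on $T$ and $0$ on the rest of $\partial\mathcal D$. Then $0\le v\le\lambda$. We put $h=v/\lambda$, extended by zero.

The first inequality in (6) holds for small $\varepsilon$. Testing the equation with $v$ gives

$$\int_E\min\{|\nabla v|^2,|\nabla v|\}\le C\lambda|T|.\tag{8}$$

Since $|T|\le C$, this implies $\int_E|\nabla h|\le C(|T|/\lambda)^{1/2}$. With (5), we obtain the second inequality in (6).

*Step 2: the Jacobi equation.* On $E\cap\mathcal B_4$ set

$$W=\sqrt{1+|\nabla v|^2},\qquad V=\frac{\nabla v}W,\qquad w=\Big(\frac12-\frac1W\Big)_+,\qquad\|Y\|^2=|Y|^2-\langle V,Y\rangle^2.$$

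Thus $|Y|/W\le\|Y\|\le|Y|$. The endomorphism $\nabla V=W^{-1}(I-V\otimes V)\nabla^2v$ has real eigenvalues and zero trace. Therefore

$$\nabla_VV=-W(I-V\otimes V)\nabla W^{-1},\qquad\operatorname{div}(\nabla_VV)=\operatorname{tr}\big((\nabla V)^2\big)+\mathrm{Ric}(V,V)\ge0.$$

Let $\xi\in C_c^\infty(\mathcal B_3)$ with $0\le\xi\le1$. Multiplying by $\xi^2w$ and integrating,

$$\int_E\|\nabla(\xi w)\|^2W\le\int_Ew^2|\nabla\xi|^2W+\int_\Sigma\xi^2w\,\langle\nabla_VV,\nu\rangle.\tag{9}$$

*Step 3: the boundary term.* On $\Sigma$ write $V=V^\top+b\nu$. Since $\operatorname{div}V=0$ and $\Sigma$ is minimal,

$$\langle\nabla_VV,\nu\rangle=V^\top(b)-b\operatorname{div}_\Sigma V^\top-\langle V^\top,\nabla_{V^\top}\nu\rangle.$$

This vanishes outside the collar $\{0\le z\le\varepsilon\}\cong\partial T\times[0,\varepsilon]$, because the data are locally constant there. In the collar $V^\top=a\,\partial_z$ with $a=v_z/W$, so

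$$\langle\nabla_VV,\nu\rangle=ab_z-ba_z+O(1).$$

The last term is bounded independently of $\varepsilon$, since $|a|,|b|\le1$.

Let $\beta=\arctan v_z$ and $\gamma=\arcsin b$. From $a^2+b^2+W^{-2}=1$ we get $a=\sin\beta\cos\gamma$ and $W^{-1}=\cos\beta\cos\gamma$. Hence

$$ab_z-ba_z=\gamma_z\sin\beta-\beta_z\cos\beta\sin\gamma\cos\gamma.$$

Define

$$\Xi(\beta,\gamma)=\sin\beta\int_0^\gamma\Big(\frac12-\cos\beta\cos s\Big)_+ds.$$

This function is bounded, Lipschitz in $\beta$, and has the continuous derivative $\partial_\gamma\Xi=w\sin\beta$. Thus, almost everywhere on each $z$-segment,

$$\big|w(ab_z-ba_z)-\partial_z\big(\Xi(\beta,\gamma)\big)\big|\le C|\beta_z|.$$

The angle $\beta$ is determined by the boundary data, and its total variation on a segment is at most $\pi$. So $\int_0^{z'}w(ab_z-ba_z)\,dz$ is bounded by an absolute constant, for all $z'\le\varepsilon$. We integrate by parts in $z$ against the product of $\xi^2$ and the area element of the collar, which is a fixed smooth function. This gives

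$$\int_\Sigma\xi^2w\,\langle\nabla_VV,\nu\rangle\le C|\partial T\cap\mathcal B_3|+O(\varepsilon).\tag{10}$$

*Step 4: iteration.* Let $F=\xi^2w^2$. Where $F>0$ we have $|\nabla v|^2/W\ge\frac34W$. Testing $\operatorname{div}V=0$ with $vF$ and using (4),

$$\frac34\int_EFW\le\lambda\int_E|\nabla F|+\lambda\int_\Sigma F\le2\lambda\int_E|\nabla F|\le4\lambda\int_E\xi w\,\|\nabla(\xi w)\|\,W.$$

By the Cauchy–Schwarz inequality, (9) and (10),

$$\int_E\xi^2w^2W\le C\lambda^2\Big(\int_Ew^2|\nabla\xi|^2W+|\partial T\cap\mathcal B_3|\Big)+O(\varepsilon).$$

Apply this to $k$ nested cut-offs between $\mathcal B_2$ and $\mathcal B_3$. Since $\int_{E\cap\mathcal B_3}w^2W\le C\lambda|T|$ by (8), we get

$$\int_{E\cap\mathcal B_2}w^2W\le C_k\big(\lambda^2|\partial T\cap\mathcal B_3|+\lambda^{2k+1}|T|\big)+O(\varepsilon).$$

Finally, $(|\nabla v|-4)_+\le16w^2W$. Dividing by $\lambda$ and taking $\varepsilon$ small proves (7). ∎

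**Lemma 4.** *Let $\mathcal B_1$ be a normalised admissible ball and let $\alpha=1/(2n+1)$. For every $F\in\mathrm{Lip}_c(\Sigma\cap\mathcal B_1)$,*

$$\|F\|_{L^{1/(1-\alpha)}(\Sigma)}\le C\int_\Sigma\big(|\nabla^\Sigma F|+|F|\big).$$

*Proof.* By approximation and the coarea formula, it suffices to consider non-empty smooth open sets $T\Subset\Sigma\cap\mathcal B_1$ and prove

$$|T|\le C\lambda\big(|\partial T|+|T|\big),\qquad\text{where }\lambda=C_1|T|^\alpha.\tag{11}$$

The constant $C_1=C_1(m)$ is fixed below. We may assume $\lambda\le1$.

Take $h$ from Lemma 3 with $k=1$, and let $\mathcal E>0$ be the right-hand side of (7). Put $F=h-\operatorname{dist}(\cdot,\mathcal B_1)$, and let $\mathcal V(l)=|E\cap\{F>1-l\}|$ for $l\in[\frac12,\frac34]$. Since $\{F>0\}\subset\mathcal B_2$,

$$\int_{E\cap\{F>1-l\}}|\nabla F|\le\frac5\lambda\mathcal V(l)+\mathcal E.\tag{12}$$

Suppose that $\mathcal V(\frac12)\ge\lambda\mathcal E$. Then (5) and (12) give $(l'-l)\mathcal V(l)^{1-1/n}\le C\mathcal V(l')/\lambda$ for $l<l'$. By (3) and (6),

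$$c\lambda^n\le\mathcal V(\tfrac34)\le4\int_Eh\le CC_1^{-n-1/2}\lambda^n.$$

This is false for large $C_1$. Hence $\mathcal V(\frac12)<\lambda\mathcal E$, and (4), (6) and (12) give

$$\tfrac12|T|-\tau\le\int_\Sigma(F-\tfrac12)_+\le6\mathcal E.$$

Letting $\tau\to0$ proves (11). ∎

## 3. Proof of the main theorem

Let $E_i,\Sigma_i,\rho_i,\nu_i$ be associated with $u_i$ as above, and set

$$E=E_1\cup E_2,\qquad\Sigma=\Sigma_1\cup\Sigma_2,\qquad U=N\setminus E,\qquad\overline U=U\cup\Sigma.$$

Section 2 also applies to $E$, since $\Omega_1\cup\Omega_2$ supports $u_1+u_2$. Define

$$\delta=\operatorname{dist}_{\hat\sigma}(E_1,E_2)\ge0,\qquad f=\rho_1+\rho_2-\delta,\qquad Z=\nu_1+\nu_2.$$

The function $f$ is $2$-Lipschitz for $\hat\sigma$, and $\inf f=0$. Almost everywhere in $N$,

$$t\langle Z,\nabla f\rangle\ge\tfrac12|Z|^2,\qquad t\,\partial_tf\le|Z|.\tag{13}$$

Indeed, $t\nabla f=Z$ in $U$. In $E_1$ we have $t\nabla f=\nu_2$, $\langle Z,\nu_2\rangle=\frac12|Z|^2$ and $\langle\nu_2,\partial_t\rangle\le\langle Z,\partial_t\rangle$. The case of $E_2$ is symmetric.

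**Lemma 5.** *Let $\varepsilon\in(0,\frac14]$. For all sufficiently large $T$ there is $X=(x,t)\in\overline U$ with*

$$T\le t\le4T,\qquad\operatorname{dist}(o,x)\le CT\log(2/\varepsilon),\qquad f(X)<\varepsilon.$$

*Proof.* We first prove the following one-step estimate.

*Claim. If $f(x_0,t_0)\le1$ and $\kappa\in(0,1]$, there is $x_1$ with $\operatorname{dist}(x_0,x_1)\le Ct_0\log(2/\kappa)$ and $f(x_1,2t_0)<f(x_0,t_0)+\kappa$.*

Rescale so that $2t_0=1$, and put $l=f(x_0,t_0)+\kappa\le2$. Suppose that $f(\cdot,1)\ge l$ on $\overline{B_{4k+1}(x_0)}$ for some $k\in\mathbb N$. Over this ball, let $w=(l-f)_+$ for $t\le1$, and $w=0$ for $t\ge1$. Lemma 2, tested with $\xi^2w$, and (13) give

$$\int_{\{w>0\}}\xi^2\frac{|Z|^2}t\le16\int t\,w^2|\nabla\xi|^2.\tag{14}$$

Here $\xi$ may be any Lipschitz function of $x$ alone that is supported in the ball. This is because $w$ is bounded, and logarithmic cut-offs $\zeta(t)$ near $t=0$ make $\int t\,\zeta'^2dt$ arbitrarily small.

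By the second inequality in (13), for almost every $x$,

$$w(x,t)^2\le\Big(\int_t^1\mathbf 1_{\{w>0\}}|Z|\frac{ds}s\Big)^2\le\log\frac1t\int_0^1\mathbf 1_{\{w>0\}}|Z|^2\frac{ds}s.$$

Since $\int_0^1t\log(1/t)\,dt=\frac14$, this and (14) give $\int\xi^2tw^2\le4\int|\nabla\xi|^2tw^2$. So $I(R)=\int_{B_R(x_0)\times(0,1)}tw^2$ satisfies $I(R)\le\frac14I(R+4)$ for $R+4\le4k+1$. Hence

$$I(1)\le2\cdot4^{-k}\,\mathrm{vol}(B_{4k+1}(x_0)).$$

On the other hand, $w\ge\kappa/2$ on $B_{\kappa/16}(x_0)\times(\frac12,\frac12+\frac\kappa{16})$. The Bishop–Gromov inequality then gives $\kappa^{m+3}\le C2^{-k}$. This fails for some $k\le C\log(2/\kappa)$, which proves the claim.

Now fix $(x_0,t_0)$ with $f(x_0,t_0)<\varepsilon/2$. Given $j$, apply the claim $j$ times, with $\kappa_i=2^{i-j-1}\varepsilon$ for $i=0,\dots,j-1$. We reach a point $X_j=(x_j,2^jt_0)$ with $f(X_j)<\varepsilon$ and

$$\operatorname{dist}(x_0,x_j)\le Ct_0\sum_{i<j}2^i\big(\log(2/\varepsilon)+j-i\big)\le C2^jt_0\log(2/\varepsilon).$$

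If $X_j\in\overline U$, take $X=X_j$. If $X_j$ is interior to $E_1$, follow a shortest $\hat\sigma$-geodesic from $X_j$ to $E_2$ until it meets $\Sigma_1$, at a point $X$. This takes length less than $\varepsilon$, and $f(X)\le f(X_j)$. The case of $E_2$ is the same. Since $2e^{2\varepsilon}<4$, a suitable choice of $j$ proves the lemma for each large $T$. ∎

*Proof of Theorem A(i).* Take $\varepsilon=\frac14$ in Lemma 5. At the resulting points, $\rho_1,\rho_2\le\delta+1$. Apply Lemma 1 to $u_1$ and $u_2$, with $T$ a small fixed multiple of $R$. ∎

The set $U$ can be arbitrarily thin between the graphs. For (ii) we therefore use a measure that also charges its boundary:

$$\mu_r(S)=|S\cap U|+r\,|S\cap\Sigma|,\qquad\mu=\mu_1.$$

In integrals against $\mu_r$, the symbol $|dF|$ means $|\nabla F|$ on $U$ and $|\nabla^\Sigma F|$ on $\Sigma$. For a normalised admissible ball we have $\mu(\mathcal B_4)\le C$. Moreover, Lemma 4 and (2), the latter applied to $F\mathbf 1_U$, give

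$$\|F\|_{L^{1/(1-\alpha)}(\mu)}\le C\int\big(|dF|+|F|\big)\,d\mu\qquad\text{for }F\in\mathrm{Lip}_c(\mathcal B_1).\tag{15}$$

**Lemma 6.** *Let $\mathcal B_1(X)$ be a normalised admissible ball, $t_0=t(X)$, and $0<s\le1/(3t_0)$. For $a\in\{0,3\}$, let $G=f+s(\operatorname{dist}(\cdot,X)-a)_+$. Then, for $0<l<k\le s$,*

$$\int_{\{G<l\}}|dG|^2\,d\mu\le\frac{Cs^3}{k-l}\,\mu(\{G<k\}).$$

*Proof.* Let $\varphi=(k-G)_+$ and $S=\{G<k\}\subset\mathcal B_{a+1}$. On $S$ we have $t_0/2\le t\le3t_0/2$ and, by (13),

$$\langle Z,\nabla\varphi\rangle\le-\frac{|Z|^2}{2t}+s|Z|\le-\frac{|Z|^2}{4t}+ts^2.\tag{16}$$

Since $Z=t\nabla f$ in $U$, Lemma 2 gives

$$\int_{S\cap U}|\nabla f|^2\le Cs^2|S|.\tag{17}$$

Let $\chi_\tau=\min\{1,\operatorname{dist}(\cdot,N\setminus E_1)/\tau\}$. On $S\cap E_1$ we have $\langle\nu_2,\nabla\varphi\rangle\le s-1/t\le-1/(3t_0)$. Apply Lemma 2 to $\nu_2$ with test function $\chi_\tau\varphi$, and let $\tau\to0$. This gives

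$$|S\cap E_1|\le3t_0\int_{\Sigma_1}\varphi\le|S\cap\Sigma_1|.\tag{18}$$

The same holds for $E_2$, so $|S|\le\mu(S)$.

Next, test $Z$ with $\chi_\tau\varphi$. On the layer $L_\tau=\{0<\chi_\tau<1\}$ we have $\tau\nabla\chi_\tau=-\nu_1+O(\tau)$ and

$$\langle Z,\nu_1\rangle\ge\tfrac12\big(1-\langle\nu_1,\nu_2\rangle^2\big)=\tfrac12t^2|\nabla^\top f|^2+O(\tau).$$

Here $\nabla^\top$ is the gradient along the hypersurfaces parallel to $\Sigma_1$. By (16),

$$\frac1{2\tau}\int_{L_\tau}\varphi\,t^2|\nabla^\top f|^2\le\tfrac32t_0s^2|S\cap E_1|+O(\tau).$$

The restrictions of $f$ to these hypersurfaces are uniformly Lipschitz, and they converge uniformly to $f|_{\Sigma_1}$. Lower semicontinuity of the Dirichlet integral and the first inequality in (18) yield

$$\int_{\Sigma_1}\varphi\,|\nabla^\Sigma f|^2\le Cs^2\int_{\Sigma_1}\varphi\le Cs^3|S\cap\Sigma_1|.$$

The same holds on $\Sigma_2$. Since $\varphi\ge k-l$ on $\{G<l\}$ and $|dG|\le|df|+s$, these estimates and (17) prove the lemma. ∎

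For $s>0$ and $J\in\mathbb N$, define

$$\phi=\min\Big\{1,\Big(1-\frac1J\log_2\frac fs\Big)_+\Big\}.$$

Thus $\phi=1$ where $f\le s$, and $\phi=0$ where $f\ge2^Js$.

**Lemma 7.** *Let $\mathcal B_r(X)$ be admissible, and suppose that $2^{J+1}s\le r/(3t(X))$. Then*

$$r\int_{\mathcal B_{3r}}|d\phi|\,d\mu_r\le CJ^{-1/2}|\mathcal B_r|.\tag{19}$$

*If in addition $X\in\overline U$ and $f(X)<s/2$, then*

$$\mu_r\big(\mathcal B_r\cap\{\phi=1\}\big)\ge c\,|\mathcal B_r|.\tag{20}$$

*Proof.* Normalise the ball. For $1\le j\le J$, apply Lemma 6 with $a=3$, with $2^{j+1}s$ in place of both $s$ and $k$, and with $l=2^js$. We get

$$\int_{\mathcal B_3\cap\{f<2^js\}}|df|^2\,d\mu\le C(2^js)^2.$$

On $\{2^{j-1}s\le f<2^js\}$ we have $|d\phi|\le C|df|/(J2^js)$. Summing over $j$ gives $\int_{\mathcal B_3}|d\phi|^2d\mu\le C/J$, and (19) follows.

For (20), take $a=0$ and let $\mathcal V(k)=\mu(\{G<k\})$ on $[s/2,s]$. This function is positive, because $X\in\overline U$ and $G(X)<s/2$. For $k<k'$, apply (15) to $(l-G)_+$ with $l=(k+k')/2$. By Lemma 6 and the Cauchy–Schwarz inequality,

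$$\mathcal V(k)^{1-\alpha}\le C\Big(\frac s{k'-k}\Big)^{3/2}\mathcal V(k').$$

So $\mathcal V(s)\ge c$ by (3). Since $\{G<s\}\subset\mathcal B_1\cap\{\phi=1\}$, this proves (20). ∎

We can now bring the points of Lemma 5 close to the vertical line over $o$.

**Lemma 8.** *Let $\eta\in(0,\frac12]$ and $\varepsilon>0$. For all sufficiently large $T$ there is $X=(x,t)\in\overline U$ with*

$$T\le t\le4T,\qquad\operatorname{dist}(o,x)\le3\eta t,\qquad f(X)<\varepsilon.$$

*Proof.* Again we begin with one step.

*Claim. There are $K>1$ and $\kappa_0>0$, depending only on $m$ and $\eta$, with the following property. If $(x,t)\in\overline U$ and $f(x,t)<\kappa\le\kappa_0$, then $f<K\kappa$ at some point $(x',\frac{11}{10}t)\in\overline U$ with $\operatorname{dist}(x,x')\le\eta t/5$.*

Normalise the ball of radius $t/10$ about $(x,t)$, so that its centre is at height $10$. Let $s=2\kappa$, and assume $2^{J+1}s\le\eta/30$. Suppose that $\phi=0$ on $\overline U\cap(B_{2\eta}(x)\times\{11\})$.

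Choose $\xi\in\mathrm{Lip}_c(B_{2\eta}(x))$ with $0\le\xi\le1$, $\xi=1$ on $B_\eta(x)$ and $|D\xi|\le2/\eta$. Put $\varphi=\xi^2(t-9)_+^2$. The function $\varphi\phi$ on $\overline U\cap\{t\le11\}$ extends by zero to a compactly supported Lipschitz function on $\overline U$. The integrals below are taken over $\{t\le11\}$.

Write $\nu^t=\langle\nu_i,\partial_t\rangle>0$ on $\Sigma_i$. The divergence theorem for $\varphi\phi\,\partial_t$ on $U$ and (19) give

$$\int_U\phi\,\partial_t\varphi+\int_\Sigma\varphi\phi\,\nu^t=-\int_U\varphi\,\partial_t\phi\le CJ^{-1/2}.$$

Both terms on the left are non-negative. Now test $\Delta_\Sigma t=0$ with $\varphi\phi$. Using $|\nabla\varphi|\le C_\eta\sqrt\varphi$ and the Cauchy–Schwarz inequality,

$$\int_\Sigma\phi\,\partial_t\varphi\le\int_\Sigma\phi\,\nu^t|\nabla\varphi|+CJ^{-1/2}\le C_\eta J^{-1/4}.$$

Since $\partial_t\varphi\ge1$ on $\mathcal B_\eta$, we obtain $\mu(\mathcal B_\eta\cap\{\phi=1\})\le C_\eta J^{-1/4}$. By (20), this measure is at least $c\eta^n$. For large $J=J(m,\eta)$ this is a contradiction, and the claim follows with $K=2^{J+1}$.

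For small $\kappa$, let $\ell$ be the least integer with $(11/10)^\ell\ge C\eta^{-1}\log(2/\kappa)$, where $C$ is the constant of Lemma 5. Then $K^\ell$ grows only like a power of $\log(1/\kappa)$. We can therefore fix $\kappa$ with $K^\ell\kappa<\min\{\varepsilon,\kappa_0\}$.

Apply Lemma 5 with $\kappa$ and $(11/10)^{-\ell}T$, and then apply the claim $\ell$ times. Let $t$ be the final height. The starting point projects within distance $\eta t$ of $o$, and the horizontal displacements add up to at most $2\eta t$. ∎

The last lemma takes the place of a strong maximum principle.

**Lemma 9.** *Let $X\in\overline U$, $t(X)=10$ and $r\in(0,1]$. If $2^{J+1}s\le r/30$ and $f(X)<s/2$, then*

$$\int_{U\cap\mathcal B_r(X)}(1-\phi)\le C\omega\,|\mathcal B_r|,\qquad\text{where }\omega=\sqrt r+r^{-n}J^{-1/2}.$$

*Proof.* Normalise $\mathcal B_1(X)$, so that $|\mathcal B_r|\ge r^n$, and put $\lambda=\sqrt r$. We first extend $\phi|_\Sigma$ to $E$.

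Multiply $\phi|_\Sigma$ by a cut-off equal to $1$ on $\mathcal B_3$. Approximate the product in $W^{1,1}$ by $\psi\in C_c^\infty(\Sigma\cap\mathcal B_4)$ with $0\le\psi\le1$. For large $p$, the coarea formula provides regular values $c_i\in(\frac{i-1}p,\frac ip)$, $1\le i\le p$, such that the sets $T_i=\{\psi>c_i\}$ satisfy

$$\frac1p\sum_i|\partial T_i\cap\mathcal B_3|\le\int_{\Sigma\cap\mathcal B_3}|\nabla^\Sigma\psi|,\qquad\Big|\psi-\frac1p\sum_i\mathbf 1_{T_i}\Big|\le\frac1p.$$

Let $h$ be the average of the functions given by Lemma 3 for the sets $T_i$, with $k=2n$. We take all approximation errors smaller than $r^n$. By convexity of the left-hand side of (7), and by (19),

$$\int_{\Sigma\cap\mathcal B_2}|h-\phi|+\int_{E\cap\mathcal B_2}\Big(|\nabla h|-\frac4\lambda\Big)_+\le C\big(J^{-1/2}+r^n\big).\tag{21}$$

The function $F=h\mathbf 1_E+\phi\mathbf 1_U$ belongs to $BV(\mathcal B_2)$. By (19) and (21), its total variation, including the jump along $\Sigma$, satisfies

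$$r\int_{\mathcal B_{2r}}|\nabla F|\le\frac{4r}\lambda|\mathcal B_{2r}|+Cr\big(J^{-1/2}+r^n\big)\le C\omega|\mathcal B_r|.$$

Let $\bar F$ be the mean of $F$ on $\mathcal B_{2r}$. By (1), $\int_{\mathcal B_{2r}}|F-\bar F|\le C\omega|\mathcal B_r|$. Applying (4) to $|h-\bar F|$ times a cut-off gives the same bound for $r\int_{\Sigma\cap\mathcal B_r}|h-\bar F|$. Using (21) once more,

$$\int_{\mathcal B_r}|\phi-\bar F|\,d\mu_r\le C\omega|\mathcal B_r|.$$

By (20), this forces $1-\bar F\le C\omega$. The lemma follows from the triangle inequality. ∎

*Proof of Theorem A(ii).* Let $S=B_R\setminus(\Omega_1\cup\Omega_2)$, so that $S\times(0,\infty)\subset U$. Fix $r,\vartheta\in(0,\frac12)$ and $J\in\mathbb N$, and define $s$ by $2^{J+1}s=10^{-4}\vartheta r$.

For large $R$, apply Lemma 8 with $\varepsilon=s/2$, $\eta=r/120$ and $T=40R/r$. Rescale so that the resulting point $X$ has height $10$. In the new units,

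$$r/16\le R\le r/4,\qquad S\times[10,10+r/2]\subset\mathcal B_r(X),\qquad|\mathcal B_r|\le Cr\,\mathrm{vol}(B_R).$$

We estimate separately the set

$$S'=\{y\in S:\ \phi(y,t)>0\text{ for all }t\in[\vartheta R,R]\}$$

and its complement in $S$.

For $y\in S\setminus S'$ and $t\in[10,10+r/2]$,

$$1\le1-\phi(y,t)+\int_{\vartheta R}^{11}|\partial_t\phi(y,t')|\,dt'.$$

The cylinder $B_R\times[\vartheta R,11]$ is covered by at most $C_{r,\vartheta}$ balls of radius $\vartheta R/10$ centred in it. They are admissible, and by the choice of $s$, (19) applies to each. We average the last inequality in $t$, integrate in $y$, and use Lemma 9. This gives

$$\mathrm{vol}(S\setminus S')\le\big(C\sqrt r+C_{r,\vartheta}J^{-1/2}\big)\,\mathrm{vol}(B_R).\tag{22}$$

For $y\in S'$ and $t\in[\vartheta R,R]$ we have $f(y,t)<1$, and hence $\rho_1(y,t)\le\delta+1$. By Lemma 1, the set $B_{At}(y)\cap\Omega_1$ contains a ball of radius $t/A$, where $A=A(m,\delta)$. The concentric ball of half that radius lies in

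$$P_t=\{z\in B_{(A+1)R}:\ t/(2A)\le\operatorname{dist}(z,S)\le At\}.$$

Letting $y$ run over a maximal $2At$-separated subset of $S'$, we deduce from the Bishop–Gromov inequality that $\mathrm{vol}(S')\le C_\delta\,\mathrm{vol}(P_t)$. The sets $P_t$ with $t=(4A^2)^{-i}R$, $i\ge0$, are pairwise disjoint. Summing over those with $t\ge\vartheta R$ gives

$$\mathrm{vol}(S')\le\frac{C_\delta}{\log(1/\vartheta)}\,\mathrm{vol}(B_R).\tag{23}$$

Estimates (22) and (23) are scale invariant and hold for all large $R$. Letting $R\to\infty$, then $J\to\infty$, and finally $r,\vartheta\to0$ proves (ii). ∎

*Proof of Theorem A(iii).* Suppose that an open set $\Omega_3$, disjoint from $\Omega_1\cup\Omega_2$, supports a solution. Apply (i) to the pair $\Omega_1,\Omega_3$. By the Bishop–Gromov inequality, $\mathrm{vol}(\Omega_3\cap B_R)/\mathrm{vol}(B_R)$ is bounded away from zero for large $R$. This contradicts (ii). ∎

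## 4. Further results

For entire solutions, Theorem A gives topological information without any growth hypothesis.

**Corollary 10.** *Let $M$ be connected and complete with $\mathrm{Ric}\ge0$, and let $u$ be a non-constant entire solution of (MSE). Then, for every $c\in\mathbb R$, the sets $\{u>c\}$ and $\{u<c\}$ are non-empty and connected. Moreover,*

$$\liminf_{R\to\infty}\frac1R\sup_{B_R}u>0,\qquad\liminf_{R\to\infty}\frac1R\sup_{B_R}(-u)>0.$$

*Proof.* If $\inf u<c<\sup u$, each component of $\{u\ne c\}$ supports the restriction of $|u-c|$. By (iii), there are exactly two components. By (i), the growth estimates hold. In particular, $u$ is unbounded above and below, so every real $c$ is allowed. ∎

The growth estimates contain $(\mathscr B)$, which is Ding's theorem [13]. They use only Lemmas 1, 2 and 5, and so require neither a gradient estimate nor a Harnack inequality.

The next statement extends Nitsche's observation that no domain in a plane sector of opening less than $\pi$ supports a solution.

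**Corollary 11.** *Let $P$ be connected and complete with $\mathrm{Ric}\ge0$. Let $M=P\times\mathbb R$ and $M^+=P\times(0,\infty)$. If $\Omega\subset M^+$ supports a solution, then $\Omega$ is connected, the solution grows at least linearly, and*

$$\mathrm{vol}\big((M^+\setminus\Omega)\cap B_R\big)=o(\mathrm{vol}(B_R)).$$

*Proof.* The set $P\times(-\infty,0)$ supports the function $(p,s)\mapsto-s$. Apply Theorem A to this set together with $\Omega$, and then together with the components of $\Omega$. ∎

**Remark 12.** The two halves of $P\times\mathbb R$ show that the number two and the linear rate in Theorem A are optimal. Some curvature condition is also necessary. In the hyperbolic plane, every half-plane supports the bounded solution $\int_0^s(4\cosh^2\tau-1)^{-1/2}d\tau$, where $s$ is the distance from its boundary, and there are infinitely many disjoint half-planes.
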